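# De Giorgi–Nash–Moser theory for finite element methods without angle conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hölder estimates of De Giorgi and Nash for standard Lagrange finite elements of any degree on Lipschitz polygons and polyhedra. The coefficients are only bounded and measurable, no angle condition or mass lumping is used, and the mesh may be graded at any algebraic rate. We deduce the weak discrete maximum principle, heat kernel bounds, maximum-norm analyticity, maximal $L^p$–$L^q$ regularity and a bounded $H^\infty$-calculus, all without logarithmic factors. We also prove maximum-norm stability of the Dirichlet and Neumann Ritz projections in nonconvex polyhedra. A counterexample shows that the theory for measurable coefficients fails in three dimensions under shape regularity alone.

## 1. Introduction

Cai, Li, Lin and Sun [CLLS] analyse a finite element method for miscible displacement by means of discrete maximal regularity. That tool requires Lipschitz coefficients and a smooth domain, and they point out that it is missing for the Neumann problem in polyhedra. For the differential equation, boundedness, Hölder continuity and (for time-independent coefficients) maximal regularity need only uniform ellipticity. We prove that the same holds for the Galerkin method.

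### Setting

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded connected polytope whose boundary is locally a Lipschitz graph. Let $S_h$ be the continuous piecewise polynomials of degree $k\ge1$ on a conforming shape-regular simplicial mesh. Put $V_h=S_h\cap H^1_0$ (Dirichlet case) or $V_h=S_h$ (Neumann case). Let $I_h$ be nodal interpolation and $P_h$ the $L^2$ projection onto $V_h$.

Let $h(x)$ be the largest diameter of a closed element containing $x$. Our only further mesh assumption is that, for some $K\ge1$ and $0\le\beta<1$,
$$h(y)\le K\,h(x)\,D(x,y)^\beta,\qquad D(x,y):=1+\frac{|x-y|}{h(x)},\qquad x,y\in\overline\Omega. \tag{G}$$
The case $\beta=0$ is quasi-uniformity. The usual graded meshes, with $h(x)\approx H^{1/(1-\beta)}+H\operatorname{dist}(x,Z)^\beta$ for a closed set $Z$, satisfy (G). The excluded value $\beta=1$ would allow every shape-regular mesh.

All coefficient matrices are real, measurable and possibly nonsymmetric, with
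$$A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2,\qquad |A\xi|\le\Lambda|\xi|.$$
With $t_n=n\tau$, $0<\tau\le1$, and $\partial_\tau u^n=(u^n-u^{n-1})/\tau$, we consider $u^n\in V_h$ satisfying
$$(\partial_\tau u^n,v)+(A^n\nabla u^n,\nabla v)=(f^n,v)+(g^n,\nabla v)\qquad\forall v\in V_h. \tag{1.1}$$
No relation is assumed between different $A^n$, or between $\tau$ and the mesh. Sequences are identified with functions constant on each $(t_{n-1},t_n]$.

Constants depend only on $\Omega,k,\Lambda,K,\beta$, the shape regularity, and the exponents, angles and final time in the statement. The exponent $\alpha\in(0,\frac14]$ depends only on $\Omega$ and $\Lambda$.

### Results

**Theorem 1 (parabolic estimates).**

(a) Let $u^0=0$, $p,q\in[2,\infty]$ and $\gamma:=\min(\alpha,1-\frac2p-\frac dq)>0$. For $t_n,t_j\le T$,
$$|u^n(x)|+\frac{|u^n(x)-u^j(x')|}{(|x-x'|+|t_n-t_j|^{1/2})^\gamma}\le C\big(\|f\|_{L^p(0,T;L^q)}+\|g\|_{L^p(0,T;L^q)}\big).$$

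(b) Let $f=0$, $g=0$ and $u^0=P_hv$. Then $\|u^n\|_{L^q}\le C\|v\|_{L^q}$ for all $n$ and $1\le q\le\infty$. Write $u^n(x)=\int\Gamma(x,y)v(y)\,dy$ and $\ell=h(x)+\sqrt{t_n}$. For $n\ge2$, $t_n\le T$, $0<|x-x'|\le\ell$ and every $m$,
$$|\Gamma(x,y)|+\Big(\frac{\ell}{|x-x'|}\Big)^{\alpha}|\Gamma(x,y)-\Gamma(x',y)|\le C_m\,\ell^{-d}\Big(1+\frac{|x-y|}\ell\Big)^{-m}. \tag{1.2}$$

Call $u\in S_h$ *discrete harmonic in a ball $B$* if $(A\nabla u,\nabla v)=0$ for all $v\in V_h$ vanishing outside $B$ and, in the Dirichlet case, $u=0$ on $B\cap\partial\Omega$.

**Theorem 2 (elliptic estimates).**

(a) Let $u\in V_h$ satisfy $(A\nabla u,\nabla v)=(f,v)+(g,\nabla v)$ on $V_h$. For $q>d$ and $\gamma=\min(\alpha,1-d/q)$,
$$\|u\|_{C^\gamma(\overline\Omega)}\le C(\|u\|_{L^2}+\|f\|_{L^q}+\|g\|_{L^q}).$$

(b) There is $L$ such that, if $u$ is discrete harmonic in $B_r=B(x,r)$ with $x\in\overline\Omega$ and $Lh(x)\le r\le\operatorname{diam}\Omega$, then
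$$\|u\|_{L^\infty(B_{r/4}\cap\Omega)}+r^\alpha[u]_{C^\alpha(B_{r/4}\cap\overline\Omega)}\le Cr^{-d/2}\|u\|_{L^2(B_r\cap\Omega)}.$$

(c) *(Weak maximum principle.)* If $u\in S_h$ and $(A\nabla u,\nabla v)=0$ for all $v\in S_h\cap H^1_0$, then
$$\|u\|_{L^\infty(\Omega)}\le C\|u\|_{L^\infty(\partial\Omega)}.$$

For time-independent $A$, define $A_h$ on $V_h$ by $(A_hu,v)=(A\nabla u,\nabla v)$. Fix $\varphi<\pi/2$ with $|\arg(A\xi\cdot\bar\xi)|\le\varphi$ for $\xi\in\mathbb C^d\setminus\{0\}$. For symmetric $A$ one can take $\varphi=0$.

**Theorem 3 (the discrete semigroup).** Let $\varphi<\nu<\pi/2$.

(a) The operators $e^{-zA_h}P_h$ for $|\arg z|\le\frac\pi2-\nu$, and $\mu(\mu+A_h)^{-1}P_h$ for $|\arg\mu|\le\pi-\nu$, have norm at most $C$ on $L^q$, $1\le q\le\infty$.

(b) If $u'+A_hu=P_hf$, $u(0)=0$ and $1<p,q<\infty$, then
$$\|u'\|_{L^p(\mathbb R_+;L^q)}+\|A_hu\|_{L^p(\mathbb R_+;L^q)}\le C\|f\|_{L^p(\mathbb R_+;L^q)}.$$

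(c) If $\psi$ is holomorphic in $|\arg\mu|<\nu$, bounded, and decays polynomially at $0$ and $\infty$, then $\|\psi(A_h)P_h\|_{L^q\to L^q}\le C\sup|\psi|$ for $1<q<\infty$.

Let $R_h$ be the Ritz projection onto $V_h$ for the Laplacian. In the Neumann case it is normalised by $\int R_hu=\int u$.

**Theorem 4 (Ritz projection).** For bounded $u\in H^1_0$ (Dirichlet) or $u\in H^1$ (Neumann),
$$\|u-R_hu\|_{L^\infty}\le C L_h\inf_{\chi\in V_h}\|u-\chi\|_{L^\infty},\qquad L_h=\begin{cases}\log(2+1/\min h),&k=1,\\ 1,&k\ge2.\end{cases}$$

**Theorem 5 (sharpness).** Let $\Omega=(-1,1)^3$, $k=1$ and $q>6$. There are a fixed symmetric uniformly elliptic $A$ and a shape-regular sequence of meshes, satisfying (G) with $\beta=1$, on which all three parts of Theorem 2 fail. On these meshes the Dirichlet semigroups $e^{-tA_h}P_h$ are not uniformly bounded on $L^q$.

### Previous results

*Hölder estimates.* Aguilera and Caffarelli [AC] treated the Laplacian on uniformly acute meshes. Diening, Scharle and Süli [DSS] treated measurable $A$ for $k=1$ on shape-regular *$A$-nonobtuse* meshes, with a sign condition on the data. They also raised the question of what shape regularity alone gives. In two dimensions, elliptic Hölder bounds follow from Meyers estimates [BR]. The three-dimensional problem was posed in [KPS]. Theorems 2 and 5 answer it without angle conditions, positively for $\beta<1$ and negatively for $\beta=1$. I know of no earlier form of Theorem 1 for measurable coefficients.

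*Maximum principle and Ritz projection.* For the Laplacian on quasi-uniform meshes, the weak maximum principle is due to Schatz [S] in polygons and to Leykekhman and Li [LL] in convex polyhedra. See [LQXY] for isoparametric elements. Li [L2, §6] lists maximum-norm stability of $R_h$ in nonconvex polyhedra as open for both boundary conditions. It was later proved for the Dirichlet problem with $k=1$ on nonobtuse meshes [GQ], and for the Neumann problem in polygons with corner refinement [L3].

*Semigroup estimates.* On quasi-uniform meshes, analyticity and maximal regularity were known for:

- smooth coefficients and domains [STW, Ge];
- Lipschitz coefficients in smooth domains [L1], with time-dependent maximal regularity in [LS2];
- $W^{1,d+\varepsilon}$ coefficients in convex polyhedra [LS1];
- the Laplacian in nonconvex polyhedra [L2].

Without quasi-uniformity, [BCT] gives resolvent bounds for $d\le2$, with a logarithm when $d=2$. Mass-lumped schemes under an angle condition are treated in [KS]. For recent work on the discrete $H^\infty$-calculus and stochastic maximal regularity, see [EN] and [BCL]; the latter treats the Dirichlet Laplacian in convex polytopes.

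Theorem 3 includes the Neumann result asked for in [CLLS]. Theorem 1(a) gives the $L^\infty(C^\gamma)$ bound that follows there from Lemmas 3.2 and 3.6, now with no regularity of the coefficient. It therefore applies directly to a coefficient computed from a numerical solution, provided that coefficient stays uniformly elliptic.

### Method

Truncations of finite element functions are not admissible test functions, which is why angle conditions have been used. We never truncate. Instead we show that every blow-up limit of discrete solutions solves *some* scalar uniformly parabolic equation, to which the classical theory applies. This combines the div–curl argument of Murat and Tartar [MT] with the compactness method of Avellaneda and Lin [AL]. The resulting constants are not explicit.

## 2. Weighted estimates

Write $\|\cdot\|$ and $\|\cdot\|_U$ for the $L^2$ norms on $\Omega$ and $U\cap\Omega$. We use inverse inequalities on elements freely. Recall that $|\Omega\cap B(x,r)|\approx r^d$ for $x\in\overline\Omega$ and bounded $r$, and that any two points of $\overline\Omega$ are joined in $\overline\Omega$ by a path of length comparable to their distance.

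Condition (G), used also with $x$ and $y$ exchanged, gives
$$h(y)\le K\,(h(x)/r)^{1-\beta}\,(r+|x-y|)\qquad\text{for }r\ge h(x), \tag{2.1}$$
$$(h(y)/h(x))^{\pm1}+D(y,x)\le C\,D(x,y)^C. \tag{2.2}$$
Call a weight $w>0$ *moderate* if $(w(y)/w(x))^{\pm1}\le CD(x,y)^C$. Such a weight is comparable to a constant $w_T$ on each element $T$. Put
$$\lambda_{x,r}(y)=(1+|y-x|^2/r^2)^{1/2}.$$
If $r\ge h(x)$, then $h\le Cr\lambda_{x,r}$ by (2.1). Hence all products of real powers of $h$ and $\lambda_{x,r}$ are moderate, uniformly in $x$ and $r$.

Define $\delta_x\in V_h$ by $(\delta_x,v)=v(x)$ for $v\in V_h$. Then $\delta_x(y)$ is the kernel of $P_h$. The next lemma adapts a classical decay argument (cf. [DDW]).

**Lemma 2.1.** For every $m$, $|\delta_x(y)|\le C_mh(x)^{-d}D(x,y)^{-m}$. Consequently $P_h$ is bounded on every $L^q$, and $\|wP_hv\|\le C\|wv\|$ for moderate $w$.

*Proof.* In the $L^2$-normalised nodal basis, the mass matrix $M$ has spectrum in a fixed interval $[c_0,C_0]$. The series $M^{-1}=C_0^{-1}\sum_n(I-M/C_0)^n$ gives $|M^{-1}_{ij}|\le Ce^{-cn_{ij}}$. Here $n_{ij}$ is the length of a shortest chain of nodes from $x_i$ to $x_j$ in which consecutive nodes share an element.

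Along such a chain $(y_n)$, the numbers $D_n=D(x_i,y_n)$ satisfy $D_{n+1}\le D_n+KD_n^\beta$. By concavity, $D_{n+1}^{1-\beta}\le D_n^{1-\beta}+K$. Thus
$$|M_{ij}^{-1}|\le C\exp(-cD(x_i,x_j)^{1-\beta}).$$
The basis functions are bounded by $Ch(x_i)^{-d/2}$, so (2.2) gives the kernel bound. The other assertions follow from Schur's test and (2.2). ∎

We also need superapproximation (cf. [DGS]). For smooth $\phi$ and $v\in S_h$, the function $e=\phi v-I_h(\phi v)$ satisfies
$$h_T^{-1}\|e\|_T+\|\nabla e\|_T\le Ch_T\big(\|\nabla\phi\|_{L^\infty(T)}\|\nabla v\|_T+\|\nabla^2\phi\|_{L^\infty(T)}\|v\|_T\big)=:Cs_T. \tag{2.3}$$
To see this, fix $y_0\in T$ and let $\phi_1$ be the affine Taylor polynomial of $\phi$ at $y_0$. Modulo a polynomial of degree at most $k$, the product $\phi v$ equals $(\phi-\phi(y_0))(v-v(y_0))+v(y_0)(\phi-\phi_1)$. Stability of $I_h$ in $W^{1,\infty}(T)$ gives (2.3).

For $v\in V_h$ we have $(I-P_h)(\phi v)=e-P_he$. Lemma 2.1 therefore gives, for moderate $w$,
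$$\|wh^{-1}(I-P_h)(\phi v)\|^2+\|w\nabla(I-P_h)(\phi v)\|^2\le C\sum_Tw_T^2s_T^2. \tag{2.4}$$

Let $r\ge h(x)$ and let $\omega$ be a fixed real power of $\lambda_{x,r}$. Taking $\phi=\omega^2$ and $w=\omega^{-1}$ yields
$$\big\|\omega^{-1}\big(\nabla P_h(\omega^2v)-\omega^2\nabla v\big)\big\|\le Cr^{-1}\|\omega v\|. \tag{2.5}$$
Test (1.1) with $P_h(\omega^2u^n)$. Since $\partial_\tau u^n\in V_h$, the first term is at least $\frac12\partial_\tau\|\omega u^n\|^2$. Hence
$$\partial_\tau\|\omega u^n\|^2+c\|\omega\nabla u^n\|^2\le C\big(r^{-2}\|\omega u^n\|^2+r^2\|\omega f^n\|^2+\|\omega g^n\|^2\big). \tag{2.6}$$
Suppose $\tau\le r^2/16$ and $t=t_n$. Among the steps contained in $(t-r^2,t-r^2/2]$, choose one where $\|\omega u\|$ is least, and sum (2.6) from there. This gives
$$\sup_{(t-r^2/2,\,t]}\|\omega u\|^2+\int_{t-r^2/2}^t\|\omega\nabla u\|^2\le C\int_{t-r^2}^t\big(r^{-2}\|\omega u\|^2+r^2\|\omega f\|^2+\|\omega g\|^2\big). \tag{2.7}$$

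**Lemma 2.2.** Suppose the elements meeting a ball $B_r$ have diameter at most $r/100$. Let $u\in S_h$ satisfy $(A\nabla u,\nabla v)=(g,\nabla v)$ for all $v\in V_h$ vanishing outside $B_r$, with $u=0$ on $B_r\cap\partial\Omega$ in the Dirichlet case. Then
$$\|\nabla u\|_{B_{0.8r}}\le C(r^{-1}\|u\|_{B_r}+\|g\|_{B_r}).$$

*Proof.* Take a cutoff $\eta$ equal to $1$ on $B_{0.8r}$ and supported in $B_{0.9r}$. Test with $I_h(\eta^2u)=\eta^2u-e$. We have $\|\eta\|_{L^\infty(T)}\|\nabla u\|_T\le\|\eta\nabla u\|_T+Cr^{-1}\|u\|_T$, so (2.3) gives
$$\|\nabla e\|_T\le Ch_Tr^{-1}(\|\eta\nabla u\|_T+r^{-1}\|u\|_T).$$
Since $h_T\|\nabla u\|_T\le C\|u\|_T$,
$$|(A\nabla u-g,\nabla e)|\le C(r^{-1}\|u\|_{B_r}+\|g\|_{B_r})(\|\eta\nabla u\|+r^{-1}\|u\|_{B_r}).$$
Ellipticity and Young's inequality finish the proof. ∎

All constants in (2.1)–(2.7) and Lemma 2.2 are invariant under rescaling.

## 3. Limits of discrete solutions

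In Sections 3 and 4, a *solution* satisfies (1.1) for all integers $n$ up to a final index. A solution of the discrete elliptic problem is a time-independent solution for every $\tau$.

Fix $r_0>0$ with the following property. For $x\in\overline\Omega$ and $r\le r_0$, the domain coincides in $B(x,8r)$, after a rotation, with an epigraph whose Lipschitz constant depends only on $\Omega$. The ball may lie entirely inside the epigraph.

Consider a sequence of meshes, coefficients, time steps and solutions. Take points $x_j$ and radii $r_j\le r_0$ with $(h_j(x_j)+\sqrt{\tau_j})/r_j\to0$. Rotate and rescale parabolically so that $x_j=0$, $r_j=1$ and the final time is $0$. Along a subsequence, the graph functions of the rescaled domains $\Omega_j$ converge locally uniformly to that of an epigraph $O$. Put $J=(-\frac12,0)$ and $\omega=\lambda_{0,1}^{-4}$.

**Lemma 3.1.** Suppose that $\omega u_j$, $\omega f_j$, $\omega g_j$ are bounded in $L^2((-1,0)\times\Omega_j)$, and that $f_j,g_j\to0$ in $L^2(J\times(B_1\cap\Omega_j))$. Then a subsequence of the $u_j$, extended by zero, converges strongly in $L^2(J\times B_1)$. The limit is a weak solution of
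$$\partial_tu=\operatorname{div}(\hat A\nabla u)\quad\text{in }J\times(B_1\cap O),$$
with the homogeneous Dirichlet or conormal condition on $B_1\cap\partial O$. The matrix $\hat A$ is real and measurable, with $\hat A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$ and $|\hat A|\le\Lambda^3$. It is time-independent if the $u_j$ and $A_j$ are.

*Proof.* **Compactness.** Put $\sigma_j=A_j\nabla u_j$. By (2.7), $\omega u_j$ is bounded in $L^\infty(J;L^2)$, and $\omega\nabla u_j$, $\omega\sigma_j$ are bounded in $L^2(J;L^2)$. Extend $u_j,\nabla u_j,\sigma_j$ by zero and pass to weak limits on $J\times B_2$. The limits vanish outside $O$, and in $O$ we denote them by $u,\nabla u,\sigma$. In the Dirichlet case the extended $u_j$ are bounded in $L^2(J;H^1(B_2))$, so $u$ has zero trace.

By (2.1), $h_j\le\varepsilon_j\lambda_{0,1}$ with $\varepsilon_j\to0$. Let $\psi\in C_c^\infty(B_1)$, with support in $O$ in the Dirichlet case. By (2.3) with $v=1$ and the proof of (2.4), both $\omega^{-1}(P_h\psi-\psi)$ and $\omega^{-1}\nabla(P_h\psi-\psi)$ tend to zero in $L^2$. Testing with $P_h\psi$ gives
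$$\partial_\tau(u_j,\psi)+(\sigma_j,\nabla\psi)\to0\quad\text{in }L^2(J).$$
Thus $\partial_tu=\operatorname{div}\sigma$, with the natural boundary condition in the Neumann case.

The same relation shows that $t\mapsto(u_j(t),\psi)$ has increments at most $C_\psi(|t-s|+\tau_j)^{1/2}$. Along a subsequence these functions converge uniformly, for each $\psi$ in a countable dense family. On a ball $B'\Subset B_1\cap O$, Rellich's theorem gives, for each $\epsilon>0$, finitely many such $\psi_i$ with
$$\|v\|_{L^2(B')}\le\epsilon\|v\|_{H^1(B')}+C_\epsilon\sum_i|(v,\psi_i)|.$$
Hence $u_j\to u$ in $L^2(J\times B')$. The Sobolev inequality bounds $u_j$ in $L^2(J;L^6(B_1))$, so spatial sets of small measure contribute uniformly little. The convergence is therefore strong on $J\times B_1$.

**The limit flux.** Let $0\le\psi\in C_c^\infty(B_1\cap O)$ and $0\le\zeta\in C_c^\infty(J)$. Test with $P_h(\psi u_j)$. By (2.4), replacing this test function by $\psi u_j$ causes an error tending to zero in $L^1(J)$. There is no error in the time-difference term, which is at least $\frac12\partial_\tau(u_j^2,\psi)$. Multiply by $\zeta$ and sum by parts to get
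$$\limsup_j\iint\zeta\psi\,\sigma_j\cdot\nabla u_j\le\iint\big(\tfrac12\zeta'\psi u^2-\zeta u\,\sigma\cdot\nabla\psi\big)=\iint\zeta\psi\,\sigma\cdot\nabla u.$$
The equality is the energy identity for $\partial_tu=\operatorname{div}\sigma$.

We have $|\nabla u_j|^2\le\Lambda\sigma_j\cdot\nabla u_j$ and $|\sigma_j|^2\le\Lambda^3\sigma_j\cdot\nabla u_j$. Weak lower semicontinuity now gives
$$|\nabla u|^2\le\Lambda\,\sigma\cdot\nabla u,\qquad|\sigma|^2\le\Lambda^3\sigma\cdot\nabla u\qquad\text{a.e.}$$
Where $\nabla u=0$, also $\sigma=0$, and we put $\hat A=I$. Elsewhere write $e=\nabla u/|\nabla u|$ and $\sigma/|\nabla u|=ae+b$ with $b\perp e$, and put
$$\hat A=aI+b\otimes e-e\otimes b.$$
Then $\hat A\nabla u=\sigma$, and $\hat A$ has the stated bounds. ∎

The classical De Giorgi–Nash–Moser theorem applies to this limit. There are $\alpha_0\in(0,1]$ and $C$, depending only on $d$, $\Lambda$ and the Lipschitz constant, such that
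$$\|u\|_{C^{\alpha_0/2,\alpha_0}([-1/4,0]\times(B_{1/2}\cap\overline O))}\le C\|u\|_{L^2(J\times(B_1\cap O))}. \tag{3.1}$$
See [AS] for the interior estimate. The boundary estimate follows by bi-Lipschitz flattening and odd or even reflection. We set $\alpha=\alpha_0/4$.

## 4. The basic Hölder estimate

Fix $x\in\overline\Omega$ and $t=t_n$. All radii are bounded by a fixed $R_0$, on which constants may depend. Put $\omega_r=\lambda_{x,r}^{-4}$ and
$$[v]_r^2=r^{-d-2}\int_{t-r^2}^t\|\omega_rv\|^2,\qquad F(r)=r^2[f]_r+r[g]_r.$$
Let $\rho=\operatorname{dist}(x,\partial\Omega)$. Put $b(r)=r/(r+\rho)$ in the Dirichlet case and $b=0$ in the Neumann case. Define the excess
$$E(r)=\min_{c\in\mathbb R}\big([u-c]_r+b(r)|c|\big),$$
and let $c_r$ be a minimiser. Since $\omega_r$ and $b(r)$ increase with $r$ and $[1]_r\approx1$,
$$E(s)+|c_s-c_r|\le C_\theta E(r)\qquad(\theta r\le s\le r). \tag{4.1}$$

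**Subtracting constants.** For $r\ge h(x)$ there are $c\in\mathbb R$ and $\chi_h\in S_h$ with $c\chi_h\in V_h$ and
$$[u-c]_r+b(r)|c|+|c|\big([1-\chi_h]_r+r[\nabla\chi_h]_r\big)\le CE(r). \tag{4.2}$$
Moreover $\chi_h=1$ on $B(x,r)\cap\Omega$ when $r/h(x)$ is large. There are three cases.

- In the Neumann case, take $c=c_r$ and $\chi_h=1$.
- In the Dirichlet case with $\rho\le4r$, we have $|c_r|\le5E(r)$. Take $c=0$ and $\chi_h=1$.
- In the Dirichlet case with $\rho>4r$, take $c=c_r$ and $\chi_h=I_h\min\{1,(2-2|\cdot-x|/\rho)_+\}$. Then $|\nabla\chi_h|\le C/\rho$ and $|1-\chi_h|\le Cr\lambda_{x,r}/\rho$, which gives (4.2).

The function $z=u-c\chi_h$ solves (1.1) with $g$ replaced by $g-cA\nabla\chi_h$.

**Lemma 4.1.** There are $\theta\in(0,\frac12)$ and $L$ such that
$$E(\theta r)\le\theta^{2\alpha}E(r)+LF(r)\qquad\text{whenever }L(h(x)+\sqrt\tau)\le r\le r_0.$$

*Proof.* Fix $\theta$, and suppose the assertion fails for each $L=j$. Rescale the counterexamples to $r=1$ and normalise so that $E_j(1)+jF_j(1)=1$. Then $E_j(\theta)>\theta^{2\alpha}$.

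By (4.2), Lemma 3.1 applies to $z_j=u_j-c_j\chi_{h,j}$. Let $z$ be the limit and $a=z(0,0)$. By (3.1), $|a|\le C$ and $|z(s,y)-a|\le C(|y|+|s|^{1/2})^{\alpha_0}$ on the smaller cylinder.

On $B_{1/2}\cap\Omega_j$ we have $u_j-c_j=z_j$, and outside $B_{1/2}$ we have $\omega_\theta\le C\theta^4\omega_1$. Splitting the integral accordingly gives
$$\limsup_j\,[u_j-c_j-a]_\theta^2\le C\theta^{2\alpha_0}+C\theta^{6-d}\le C\theta^{2\alpha_0}.$$

In the Dirichlet case we must also bound $b_j(\theta)|c_j+a|$. If $\rho_j>4$ along a subsequence, then $b_j(\theta)\le2\theta b_j(1)$, so this term is at most $C\theta$. Otherwise we may assume $c_j=0$ and $\rho_j\to\rho\le4$. The boundary condition and (3.1) give $|a|\le C\rho^{\alpha_0}$. The term then has limit at most $C\theta\rho^{\alpha_0}/(\theta+\rho)\le C\theta^{\alpha_0}$.

Thus $\theta^{\alpha_0/2}\le C\theta^{\alpha_0}$, with $C$ independent of $\theta$. This is false for small $\theta$. ∎

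Let $Q_r=(t-r^2,t]\times(B(x,r)\cap\Omega)$.

**Proposition 4.2.** Let $0<\gamma\le\alpha$ and $h(x)+2\sqrt\tau\le R\le R_0$. Suppose $E(R)\le N$ and $F(r)\le N(r/R)^\gamma$ for $0<r\le R$. Then
$$\Big(\frac1{|Q_r|}\int_{Q_r}|u-u(t,x)|^2\Big)^{1/2}\le CN(r/R)^\gamma\qquad(0<r\le R). \tag{4.3}$$

*Proof.* Write $h=h(x)$, $r_1=h+2\sqrt\tau$ and $N_1=N(r_1/R)^\gamma$. Iterate Lemma 4.1, using (4.1) for radii comparable to $r_1$ or larger than $r_0$. Summing the differences of the constants $c_r$ along the iteration gives
$$E(r)+[u-c_{r_1}]_r\le CN(r/R)^\gamma\qquad(r_1/6\le r\le R). \tag{4.4}$$
It remains to show $|u(t,x)-c_{r_1}|\le CN_1$ and to treat smaller radii.

*Case 1: $\sqrt\tau\le h/4$.* Apply (2.7) to $z$ with $r=h$, and use (4.2) and (4.4):
$$\sup_{(t-h^2/2,\,t]}\|\omega_h(u-c_{r_1})\|^2+\int_{t-h^2/2}^t\|\omega_h\nabla u\|^2\le Ch^dN_1^2.$$
Elements within distance $Ch$ of $x$ have diameter comparable to $h$. On these elements and at these times, inverse inequalities give $|u-c_{r_1}|+h|\nabla u|\le CN_1$.

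Lemma 2.1 gives $\|\omega_h^{-1}\delta_x\|+h\|\omega_h^{-1}\nabla\delta_x\|\le Ch^{-d/2}$. Test (1.1) with $\delta_x$, sum in time and use Cauchy–Schwarz:
$$|u(t,x)-u(s,x)|\le CN_1(t-s)^{1/2}/h\qquad(t-h^2/2<s\le t).$$
Hence $|u-u(t,x)|\le CN_1r/h$ on $Q_r$ for $r\le h/2$. For $r\ge h/2$, use (4.4).

*Case 2: $\sqrt\tau>h/4$.* Now $2\sqrt\tau\le r_1\le6\sqrt\tau$. The last two steps each occupy a fixed fraction of $(t-r_1^2,t]$, so
$$\|\omega_{r_1}(u^n-c_{r_1})\|+\|\omega_{r_1}(u^{n-1}-c_{r_1})\|\le Cr_1^{d/2}N_1. \tag{4.5}$$
Regard $u^n$ as a time-independent solution, with an arbitrarily small time step and with sources $f^n-\partial_\tau u^n$ and $g^n$. Its excess at radius $r_1$ is at most $CN_1$. For $r\le r_1$, its source quantity is at most
$$CF(r)+C(r/r_1)^{2-d/2}N_1\le CN_1(r/r_1)^\gamma,$$
because $d\le3$.

Apply Case 1 with $R=r_1$. It bounds the root mean square of $u^n-u^n(x)$ on $B(x,r)\cap\Omega$ by $CN_1(r/r_1)^\gamma$ for all $r\le r_1$. This is (4.3) for $r\le\sqrt\tau$. Taking $r=r_1$ and using (4.5) gives $|u^n(x)-c_{r_1}|\le CN_1$. Then (4.4) covers $r\ge\sqrt\tau$. ∎

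Suppose the hypotheses hold at two points $(t,x)$ and $(t',x')$, with $[u]_R\le N$ in place of $E(R)\le N$. Put $\varrho=|x-x'|+|t-t'|^{1/2}$. Then
$$|u(t,x)|\le CN,\qquad|u(t,x)-u(t',x')|\le CN(\varrho/R)^\gamma. \tag{4.6}$$
The first bound follows from (4.3) at $r=R$, and it implies the second when $2\varrho>R$. Otherwise assume $t'\le t$, and compare (4.3) on $Q_\varrho(t',x')\subset Q_{2\varrho}(t,x)$, as in Campanato's argument.

## 5. Proof of Theorem 1

**(a)** Extend $u,f,g$ by zero to $t\le0$, and take $R=\operatorname{diam}\Omega+2$. Let $N$ be the sum of the norms of $f$ and $g$. The usual energy estimate gives $[u]_R\le CN$. Hölder's inequality gives $F(r)\le CNr^{1-2/p-d/q}$. Now apply (4.6).

**(b)** Write $u^n=Uv$, and let $n\ge1$, $t_n\le T$. Apply (2.6) with $r$ a large fixed multiple of $\ell$. Gronwall's inequality gives, for every fixed real $s$,
$$\|\lambda_{x,\ell}^su^j\|\le C\|\lambda_{x,\ell}^sv\|\qquad(0\le j\le n). \tag{5.1}$$
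We claim that, for $0<|x-x'|\le\ell$,
$$|Uv(x)|+\Big(\frac\ell{|x-x'|}\Big)^\alpha|Uv(x)-Uv(x')|\le CN,\qquad N:=\ell^{-d/2}\|\lambda_{x,\ell}^{-m}v\|, \tag{5.2}$$
for every $m\ge4$. Sections 3 and 4 hold verbatim with the weight exponent $4$ replaced by $m$. Only the constants change, and $\alpha$ does not. We use that version here.

If $t_n\le h(x)^2$, then (5.2) follows from (5.1) and inverse inequalities. Otherwise $t_n\approx\ell^2$. Put $w^j=(j/n)u^j$ for $0\le j\le n$, and $w^j=0$ for $j<0$. This solves (1.1) with $g=0$ and with $f^j=u^{j-1}/t_n$ for $j\ge1$. Take $R=(2K+2)\ell$. By (5.1), at both $x$ and $x'$,
$$[w]_R\le CN,\qquad F(r)\le CN(r/R)^{2-d/2}.$$
So (4.6) proves (5.2).

In particular $\|Uv\|_{L^\infty}\le C\|v\|_{L^\infty}$ for $t_n\le2$. For larger times, apply (5.2) on a final interval of length between $1$ and $2$, and use $L^2$ contractivity before it. The adjoint $U^*$ has the same form as $U$, with transposed coefficients in reverse order. Duality and interpolation give all the $L^q$ bounds.

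For $n\ge2$, write $U=U_2U_1$, where each factor has between $n/3$ and $2n/3$ steps. Let $\Gamma_1$ be the kernel of $U_1$, and put $\ell'=h(y)+\sqrt{t_n}$. Estimate (5.2) for $U_1^*$ gives
$$\|\lambda_{y,\ell'}^{m}\Gamma_1(\cdot,y)\|\le C\ell'^{-d/2}. \tag{5.3}$$
Apply (5.2) for $U_2$ to $v=\Gamma_1(\cdot,y)$. The left side of (1.2) is then at most
$$C(\ell\ell')^{-d/2}\sup(\lambda_{x,\ell}\lambda_{y,\ell'})^{-m}\le C(\ell\ell')^{-d/2}\Big(1+\frac{|x-y|}{\ell+\ell'}\Big)^{-m}.$$
The function $h+\sqrt{t_n}$ also satisfies (G), with constant $K+1$. With $X=1+|x-y|/\ell$, it follows that $cX^{-C}\le\ell'/\ell\le CX^\beta$. The last bound is therefore at most $C_m\ell^{-d}X^{C-m(1-\beta)}$, where the $C$ in the exponent does not depend on $m$. Since $m$ is arbitrary, (1.2) follows. ∎

## 6. Proof of Theorem 2

**(a)** Apply (4.6) to the time-independent solution, as for Theorem 1(a) with $p=\infty$.

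**(b)** By (2.1), for large $L$ the elements meeting $B_r$ have diameter at most $r/100$. Let $\eta$ be a cutoff equal to $1$ on $B_{0.7r}$ and supported in $B_{0.75r}$. Put $z=I_h(\eta u)\in V_h$. Lemma 2.2 gives $\|z\|+r\|\nabla z\|\le C\|u\|_{B_r}$.

Let $\zeta$ be a cutoff equal to $0$ on $B_{0.55r}$ and to $1$ outside $B_{0.6r}$. For $v\in V_h$, the function $v-I_h(\zeta v)$ is supported where $z=u$. Hence, with $U=B_r\setminus B_{r/2}$,
$$|(A\nabla z,\nabla v)|=|(A\nabla z,\nabla I_h(\zeta v))|\le C\|\nabla z\|\big(\|\nabla v\|_U+r^{-1}\|v\|_U\big).$$
By the Riesz representation theorem, $z$ solves the discrete elliptic problem with sources satisfying
$$f=0,\ g=0\ \text{ outside }U,\qquad r^2\|f\|+r\|g\|\le C\|u\|_{B_r}. \tag{6.1}$$
Put $N=r^{-d/2}\|u\|_{B_r}$. At every point of $B_{r/4}\cap\overline\Omega$ we have $[z]_r\le CN$ and $F(s)\le CNs/r$ for $s\le r$. Apply (4.6) with $R=r$ and small $\tau$.

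For part (c) we need a Harnack inequality with a small defect.

**Lemma 6.1.** There is $H\ge2$ such that for each $\epsilon>0$ there is $L_\epsilon$ with the following property. If $B_r=B(x,r)\subset\Omega$, $L_\epsilon h(x)\le r\le r_0$, and $w\ge0$ is discrete harmonic in $B_r$, then
$$\sup_{B_{r/4}}w\le H\inf_{B_{r/4}}w+\epsilon\sup_{B_r}w.$$

*Proof.* Let $H\ge2$ be a constant in Moser's Harnack inequality for concentric balls of radius ratio $2$ and the class of matrices $\hat A$ in Lemma 3.1 [GT, §8.8].

Suppose there are counterexamples $w_j$ with $h_j(x_j)/r_j\to0$ and $\sup_{B_{r_j}}w_j=1$. Cut them off as above. By (6.1), Lemma 3.1 applies at radius $r_j/2$. The limit is a nonnegative solution of $\operatorname{div}(\hat A\nabla w)=0$ in the unit ball. By part (b), convergence is uniform on the half ball. There the limit satisfies $\sup w\ge H\inf w+\epsilon$, a contradiction. ∎

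**(c)** Let $M=\|u\|_{L^\infty(\Omega)}$ and $M_0=\|u\|_{L^\infty(\partial\Omega)}$. We may assume $M=u(x_0)>M_0$ for some $x_0\in\Omega$. Then $w=M-u$ takes values in $[0,2M]$, vanishes at $x_0$, and is not identically zero.

*Step 1: $u$ is large at a point within a few elements of the boundary.* Put $r(y)=c\operatorname{dist}(y,\partial\Omega)$, with $c\le\frac12$ so small that $r\le r_0$. Let $n(y)$ be the least $n$ for which there is a chain
$$x_0=y_0,\ y_1,\dots,y_n=y\quad\text{in }\Omega,\qquad|y_{i-1}-y_i|<r(y_i)/4.$$
It is finite because $\Omega$ is connected. Dividing a segment into eight parts shows that $n\le n(y)+8$ on $B(y,r(y))$.

Let $\Theta=8H$. Choose $y$ at which $\Theta^{-n}w$ exceeds half its supremum. Then $w(y)>0$, so $y\ne x_0$. Let $y'$ be the predecessor of $y$ in a shortest chain. The choice of $y$ gives
$$w(y')\le2\Theta^{-1}w(y),\qquad\sup_{B(y,r(y))}w\le2\Theta^8w(y).$$
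Take $\epsilon=\Theta^{-8}/8$. If $r(y)\ge L_\epsilon h(y)$, Lemma 6.1 gives $w(y)\le\frac14w(y)+\frac14w(y)$, which is impossible. Hence $\operatorname{dist}(y,\partial\Omega)\le Ch(y)$.

Let $x$ be a boundary point nearest to $y$. By (2.2), $h(x)\approx h(y)$. Since $\Theta\ge16$,
$$u(y')\ge\tfrac34M,\qquad|y'-x|\le C_1h(x). \tag{6.2}$$

*Step 2: the estimate near $x$.* Put $R=L'h(x)$, with $L'$ a large constant to be fixed. Let $u_b\in S_h$ agree with $u$ at the boundary nodes in $B(x,2R)$ and vanish at all other nodes. Let $u_1\in S_h$ solve the homogeneous discrete equation with the boundary values of $u_b$.

Elements within distance $CR$ of $x$ have diameter comparable to $h(x)$, with constants depending on $L'$. Thus
$$\|\nabla u_1\|\le C\|\nabla u_b\|\le C(L')h(x)^{d/2-1}M_0.$$
Inverse inequalities and $|u_1(x)|\le CM_0$ give $|u_1|\le C(L')M_0$ on $B(x,R)\cap\Omega$.

If $R>\operatorname{diam}\Omega$, then $u=u_1$ and we are done. Otherwise $u-u_1$ is discrete harmonic in $B(x,R)$ with zero boundary values there. Part (b) gives
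$$|(u-u_1)(y')|\le C(C_1/L')^\alpha\big(M+C(L')M_0\big).$$
Fix $L'$ so that $C(C_1/L')^\alpha\le\frac14$. Then (6.2) yields $\frac34M\le\frac14M+CM_0$. ∎

## 7. Proof of Theorem 3

Fix $\vartheta<\pi/2-\varphi$. For $|\arg z|\le\vartheta$, let $\Gamma_z$ be the kernel of $e^{-zA_h}P_h$. Letting $\tau\to0$ on a fixed mesh shows that (5.2) and (5.3) hold for the semigroup at real times.

Along a ray, $u(t)=\exp(-te^{i\theta}A_h)v$ with $v\in V_h$ satisfies
$$\tfrac12\tfrac d{dt}\|\omega u\|^2=-\operatorname{Re}\,e^{i\theta}(A\nabla u,\nabla P_h(\omega^2u)).$$
For $|\theta|<\pi/2-\varphi$, (2.5) bounds the right side by $C_\theta r^{-2}\|\omega u\|^2$. So (5.1) also holds at complex times.

For $|z|\le1$, take $s=\epsilon|z|$ with $\epsilon$ small and fixed, and write
$$\Gamma_z(\cdot,y)=e^{-sA_h}e^{-(z-2s)A_h}\Gamma_s(\cdot,y).$$
The middle factor preserves the bound (5.3). The end of Section 5 therefore gives
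$$\Gamma_z\text{ satisfies (1.2) with }\ell=h(x)+|z|^{1/2}\qquad(|z|\le1). \tag{7.1}$$
For $|z|\ge1$, use the same factorisation with $s=\epsilon$. The middle factor decays exponentially in $L^2$ by Poincaré's inequality. In the Neumann case this holds after subtracting the mean, which the semigroup preserves. Thus
$$|\Gamma_z(x,y)|\le C,\qquad|\Gamma_z(x,y)-\Gamma_z(x',y)|\le C|x-x'|^\alpha e^{-c|z|}\qquad(|z|\ge1). \tag{7.2}$$

**(a)** These bounds give $|e^{-zA_h}P_hv|\le C\mathcal Mv$, where $\mathcal M$ is the Hardy–Littlewood maximal operator and $v$ is extended by zero. Take $\vartheta>\pi/2-\nu$. The Laplace transform along a suitable ray gives
$$|\mu(\mu+A_h)^{-1}P_hv|\le C\mathcal Mv\qquad(|\arg\mu|\le\pi-\nu). \tag{7.3}$$
This proves the $L^\infty$ bounds. The same bounds for $A^T$, duality and interpolation give the rest.

**(b)** The Fefferman–Stein inequality [FS] says that $\mathcal M$ is bounded on $L^q(\ell^2)$ for $1<q<\infty$. By (7.3), the operators $m(\xi)=i\xi(i\xi+A_h)^{-1}P_h$, $\xi\in\mathbb R\setminus\{0\}$, are therefore $R$-bounded on $L^q$, uniformly in the mesh. So are the operators $\xi m'(\xi)=m(\xi)-m(\xi)^2$. Weis's theorem [W] states that these two $R$-bounds control the norm of $m$ as a Fourier multiplier on $L^p(\mathbb R;L^q)$. This multiplier maps $f$ to $u'$, which proves (b). By [KLL], the estimate also passes to the backward Euler method.

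**(c)** Let $\sup|\psi|=1$. The $L^2$ bound holds because the numerical range of $A_h$ lies in the sector of angle $\varphi$ [CD]. Let $\mathcal K$ be the kernel of $\psi(A_h)P_h$. By the Calderón–Zygmund theorem on the doubling space $\Omega$ [CW], applied for both $A$ and $A^T$, it suffices to prove Hörmander's condition
$$\int_{|y-x|\ge2\varrho}|\mathcal K(x,y)-\mathcal K(x',y)|\,dy\le C,\qquad\varrho=|x-x'|. \tag{7.4}$$

We use the representation in [DR]. Choose $\varphi<\nu'<\nu$ and $\pi/2-\nu'<\vartheta<\pi/2-\varphi$. In Cauchy's formula over $\arg\mu=\pm\nu'$, write each resolvent as a Laplace integral over $\arg z=\pm\vartheta$. This gives
$$\psi(A_h)=\int\eta(z)e^{-zA_h}\,dz,\qquad|\eta(z)|\le C/|z|,$$
with the integral taken over the two rays. The same formula holds with a positive number in place of $A_h$. Put $s=\min(h(x),h(x'))^2$. Then
$$\mathcal K(x,\cdot)=\psi(1/s)\delta_x+\int\eta(z)\big(\Gamma_z(x,\cdot)-e^{-z/s}\delta_x\big)\,dz,$$
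and likewise at $x'$.

Lemma 2.1 gives $\|\delta_x\|_{L^1}\le C$. It also gives $|\nabla P_hv|\le Ch^{-1}\|v\|_{L^\infty}$, and so
$$\|A_h^*\delta_x\|_{L^1}\le C\int h^{-1}|\nabla\delta_x|\le Ch(x)^{-2}.$$
By (a), $\|\Gamma_z(x,\cdot)-e^{-z/s}\delta_x\|_{L^1}\le C|z|/s$. Hence the range $|z|\le s$ contributes a bounded amount to (7.4). So do the terms $\psi(1/s)\delta_x$ and, for $|z|\ge s$, $e^{-z/s}\delta_x$.

Finally, (7.1), (7.2) and (G) give, for $|z|\ge s$,
$$\int_{|y-x|\ge2\varrho}|\Gamma_z(x,y)-\Gamma_z(x',y)|\,dy\le C\begin{cases}(|z|^{1/2}/\varrho)^{1-\beta},&|z|\le\varrho^2,\\(\varrho/|z|^{1/2})^\alpha,&|z|\ge\varrho^2.\end{cases}$$
In the first case we estimated the two tails separately, using $h(x)+h(x')\le Cs^{(1-\beta)/2}\varrho^\beta$. The right side has a bounded integral against $|dz|/|z|$. This proves (7.4). ∎

## 8. Proof of Theorem 4

Here $A=I$. Since $R_h$ is a projection, it suffices to prove $|R_hu(x)|\le CL_h\|u\|_{L^\infty}$. Put $\kappa=0$ in the Dirichlet case and $\kappa=1/|\Omega|$ in the Neumann case. The discrete Green function
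$$G=\int_0^\infty(\Gamma_t(\cdot,x)-\kappa)\,dt$$
satisfies $(\nabla G,\nabla v)=v(x)-\kappa(1,v)$ on $V_h$. Hence $R_hu(x)=(\nabla G,\nabla u)+\kappa(1,u)$. Integrating by parts on each element reduces the theorem to
$$\sum_T\operatorname{res}_T(G)\le CL_h,\qquad\operatorname{res}_T(v):=\int_T|\Delta v|+\int_{\partial T}\big|[\![\partial_nv]\!]\big|. \tag{8.1}$$
On boundary faces, the jump means $\partial_nv$ in the Neumann case and $0$ in the Dirichlet case.

### A Hölder bound for $G$

Put $s(y)=h(x)+|x-y|$, which is comparable to $h(y)+|x-y|$ by (2.1). Let $\underline s=\min(s(y),s(y'))$. For $t\le1$, (7.1) gives
$$|\Gamma_t(y,x)-\Gamma_t(y',x)|\le C|y-y'|^\alpha(\underline s+\sqrt t)^{-d-\alpha}.$$
Indeed, use the Hölder bound if $|y-y'|\le h(y)+\sqrt t$, and the two size bounds otherwise. Integrating in $t$ and using (7.2), we obtain
$$|G(y)-G(y')|\le C|y-y'|^\alpha\,\underline s^{\,2-d-\alpha}. \tag{8.2}$$

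### The residual away from edges

Put $\nu_k=0$ for $k=1$ and $\nu_k=\alpha/2$ for $k\ge2$.

**Lemma 8.1.** Suppose a conforming shape-regular mesh covers $B_R=B(y,R)$, satisfies (2.1) with centre $y$, and $R/h(y)$ is sufficiently large. Let $w$ be a finite element function with $(\nabla w,\nabla v)=-\kappa(1,v)$ for all finite element functions $v$ vanishing outside $B_R$. Then, for an element $T\ni y$,
$$\operatorname{res}_T(w)\le\kappa|T|+C|T|\big(R^{-2}\operatorname{osc}_{B_R}w+\kappa\big)(h(y)/R)^{\nu_k}.$$

*Proof.* Define
$$e(r)=\min_p\,r^{-2-d/2}\|w-p\|_{L^2(B_r)},$$
where $p$ ranges over polynomials of degree at most two with $\Delta p=\kappa$. Let $p_r$ be the minimiser. Put $\varepsilon(r)=(h(y)/r)^{1-\beta}$ if $k=1$, and $\varepsilon(r)=0$ if $k\ge2$. We claim that for some $\theta$ and $L$,
$$e(\theta r)\le\theta^{1/2}e(r)+L\varepsilon(r)|\nabla^2p_r|\qquad(Lh(y)\le r\le R). \tag{8.3}$$

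Suppose this fails for each $L=j$. Rescale to $r=1$ and normalise so that $e(1)+j\varepsilon(1)|\nabla^2p_1|=1$. Then $e(\theta)>\theta^{1/2}$. The function $z_j=w-I_hp_1$ satisfies
$$(\nabla z_j,\nabla v)=(\nabla(p_1-I_hp_1),\nabla v),\qquad\|p_1-I_hp_1\|_{W^{1,\infty}(B_1)}\le C/j.$$
By Lemma 2.2, a subsequence converges weakly in $H^1(B_{0.8})$ and strongly in $L^2(B_{0.8})$. Testing with interpolants of smooth functions shows that the limit is harmonic. Adding its quadratic Taylor polynomial to $p_1$ gives $e(\theta)\le C\theta+o(1)$. This is a contradiction for small $\theta$, and (8.3) follows.

Let $r_i=\theta^iR$, $e_i=e(r_i)$ and $a_i=|\nabla^2p_{r_i}|$. Equivalence of norms on polynomials gives
$$a_{i+1}\le a_i+C_2e_i,\qquad a_0+e_0\le C(R^{-2}\operatorname{osc}_{B_R}w+\kappa).$$
By (8.3), the numbers $b_i=a_i+C_2(1-\theta^{1/2})^{-1}e_i$ satisfy $b_{i+1}\le(1+C\varepsilon(r_i))b_i$. The sum of the $\varepsilon(r_i)$ over $r_i\ge Lh(y)$ is bounded, so $e_i\le Cb_0$. For $k\ge2$, (8.3) gives the stronger bound $e_i\le\theta^{i/2}e_0$.

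Stop at the last $r_i\ge Lh(y)$. We may take $L$ so large that $B_{r_i}$ contains $T$ and its neighbours. Inverse inequalities give $\operatorname{res}_T(w-p_{r_i})\le C|T|e_i$, while $\operatorname{res}_T(p_{r_i})=\kappa|T|$. ∎

### Summation

Fix a triangulation of $\partial\Omega$, independent of the mesh, and let $\Sigma$ be its $(d-2)$-skeleton. Put
$$\rho(y)=h(y)+\operatorname{dist}(y,\Sigma\cup\{x\}).$$
We claim that, for $y\in T$,
$$|T|^{-1}\operatorname{res}_T(G)\le\kappa+C\rho(y)^{\alpha-2}s(y)^{2-d-\alpha}\big(h(y)/\rho(y)\big)^{\nu_k}. \tag{8.4}$$
If $\rho(y)/h(y)$ is bounded, this follows from (8.2) and inverse inequalities on $T$ and its neighbours.

Otherwise take $R=c\operatorname{dist}(y,\Sigma\cup\{x\})\approx\rho(y)$. For small $c=c(\Omega)\le\frac14$, the set $\Omega\cap B(y,2R)$ is either the whole ball or its intersection with a half-space. In the second case, reflect the elements meeting $B(y,R)$ across the boundary plane. Extend $G$ oddly in the Dirichlet case and evenly in the Neumann case.

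Splitting test functions into odd and even parts shows that the extension satisfies the equation of Lemma 8.1. The reflected mesh satisfies (2.1) with centre $y$, because reflection from the side of $y$ does not decrease the distance to $y$. Lemma 8.1 and (8.2) now give (8.4). The term $\kappa$ inside the parentheses of the lemma is absorbed because $\rho$ and $s$ are bounded above.

The set $\Sigma\cup\{x\}$ lies in a bounded number of affine subspaces of codimension two. Thus
$$\int_{\Omega\cap B(x,2S)}\rho^{a-2}\le C_aS^{d+a-2}\qquad(0<a\le2).$$
On the shell $\{S\le s<2S\}$ with $S=2^ih(x)$, (2.1) gives $h\le CS\,2^{-i(1-\beta)}$. Taking $a=\alpha-\nu_k$, we see that the last term of (8.4) has integral at most $C2^{-i(1-\beta)\nu_k}$ over this shell.

For $k\ge2$ these bounds are summable. For $k=1$ there are at most $C\log(2+1/h(x))$ shells. This proves (8.1). ∎

## 9. Proof of Theorem 5

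**The mesh.** Triangulate $\partial\Omega$ and order its vertices. For each triangle with vertices $p_1<p_2<p_3$, put $p_i'=p_i/2$ and take the tetrahedra
$$[p_1,p_2,p_3,p_3'],\qquad[p_1,p_2,p_2',p_3'],\qquad[p_1,p_1',p_2',p_3'].$$
These triangulate the shell $S=\overline\Omega\setminus\frac12\Omega$. Their dyadic dilates form a conforming mesh $\mathcal T$ of $\mathbb R^3\setminus\{0\}$.

Fix $a\in(3/q,1/2)$. Assign distinct values in $[1,2^a)$ to the vertices on $\partial\Omega$. Extend them to a continuous $\mathcal T$-piecewise affine function with $u(x/2)=2^au(x)$. Then $u\approx|x|^{-a}$, $u\in H^1(\Omega)\setminus L^{3/a}(\Omega)$, and $u$ is nonconstant on every face.

**The flux.** We seek a piecewise constant field $\sigma$ with $\sigma(x/2)=2^{1+a}\sigma(x)$ such that $\sigma\cdot\nabla u>0$ on every element and
$$\int\sigma\cdot\nabla\phi=0\quad\text{for every nodal basis function }\phi\text{ of }\mathcal T. \tag{9.1}$$
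Such fields are determined by their values on $S$. By scaling, the integral in (9.1) equals $\int_S\sigma\cdot\nabla v_\phi$, where
$$v_\phi(x)=\sum_{j\in\mathbb Z}2^{(a-1)j}\phi(2^{-j}x).$$
This function lies in the space $W$ of continuous piecewise affine $v$ with $v(x/2)=2^{1-a}v(x)$. So it suffices to find $\sigma$ orthogonal on $S$ to $\nabla W$ and lying in the open convex cone $\{\sigma\cdot\nabla u>0\text{ on every element}\}$.

Suppose there is none. Finite-dimensional separation gives $v\in W$, with $\nabla v\not\equiv0$, such that $\int_S\sigma\cdot\nabla v\ge0$ on the cone. The cone is a product of half-spaces, so $\nabla v=\mu_T\nabla u$ on each element $T\subset S$. By scaling this holds on all elements, with $\mu_{T/2}=2^{1-2a}\mu_T$.

Tangential gradients are continuous across faces, and that of $u$ is never zero. Hence all the $\mu_T$ are equal. Since $a\ne\frac12$, they vanish, a contradiction. Thus $\sigma$ exists.

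**The coefficient.** Put
$$A=\frac{\sigma\otimes\sigma}{\sigma\cdot\nabla u}+I-\frac{\nabla u\otimes\nabla u}{|\nabla u|^2}.$$
This matrix is symmetric and positive definite, and $A\nabla u=\sigma$. It is invariant under $x\mapsto x/2$, so it takes finitely many values and is uniformly elliptic.

**Finite meshes.** Let $\mathcal T_n$ consist of the first $n$ shells in $\Omega$ and the cones from the origin over the triangles of $2^{-n}\partial\Omega$. Only finitely many element shapes occur, and $h(x)\approx|x|+2^{-n}$. So (G) holds with $\beta=1$.

Let $v$ be a Dirichlet test function on $\mathcal T_n$. It is also $\mathcal T$-piecewise affine. Setting its $\mathcal T$-nodal values to zero in $2^{-j}\overline\Omega$ changes $\int\sigma\cdot\nabla v$ by $O(2^{j(a-1)})$. Letting $j\to\infty$ in (9.1) gives $(A\nabla u,\nabla v)=0$.

Let $u_n$ be the discrete harmonic function on $\mathcal T_n$ with the boundary values of $u$. Apply Céa's lemma, comparing with the function that agrees with $u$ on the $n$ shells and vanishes at the origin:
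$$\|\nabla(u-u_n)\|\le C2^{-n(1/2-a)}\to0.$$
By Fatou's lemma, $\|u_n\|_{L^{3/a}(B)}\to\infty$ for every ball $B\subset\Omega$ centred at $0$. The boundary values are fixed and the $H^1$ norms are bounded. So Theorem 2(b) and (c) fail.

Let $u_b$ be the piecewise affine function equal to $u$ on $\partial\Omega$ and to zero on $\frac12\Omega$. The functional $v\mapsto-(A\nabla u_b,\nabla v)$ depends only on $v|_S$, which ranges over a fixed finite-dimensional space. It therefore equals $(f,v)$ for a bounded $f$ independent of $n$. Thus $u_n-u_b=A_h^{-1}P_hf$, and Theorem 2(a) fails.

Finally, suppose the semigroups were uniformly bounded on $L^q$. Interpolation with their exponential decay on $L^2$ would give uniform exponential decay on $L^{3/a}$. Integrating in time would bound $A_h^{-1}P_hf$ in $L^{3/a}$, a contradiction. ∎
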